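\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{lem}{Lemma}
\newtheorem{propn}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\uu}{\mathfrak u}
\newcommand{\nn}{\mathfrak n}
\newcommand{\lm}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\VE}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rd}[1]{\lfloor #1\rceil}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}
\title{The Scales of Finite Configurations in Dense subsets of $\mathbb{Z}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{M1} and \cite{M2} Magyar showed that dense subsets of $\Z^d$ contain an isometric copy of $\sqrt\lm P$ for every large $\lm$ in a progression $q^2\Z$, provided $P$ is a non-degenerate simplex and $d$ is large. Examples of Bourgain and Graham rule this out when $P$ does not lie on a sphere. We determine what replaces the progression in general: for any finite $P$, in a dimension depending only on $P$, every dense set contains $\sqrt\lm P$ for all positive $\lm$ in a nil-Bohr set. In particular these $\lm$ have bounded gaps. We also show that every nil-Bohr condition is needed, already for arithmetic progressions.
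\end{abstract}
\maketitle
\setlength{\parskip}{4pt}

\section{Introduction}

\subsection{Large copies of configurations and existing results}

By a theorem of Bourgain \cite{B}, extending one of Furstenberg, Katznelson and Weiss \cite{FKW}, a set of positive upper density in $\R^d$ contains isometric copies of all large dilates of any non-degenerate simplex with at most $d$ vertices.

In the lattice the relevant notion of size is the \emph{upper Banach density}
\[\delta^*(A):=\lim_{N\to\infty}\sup_{x\in\Z^d}N^{-d}\,|A\cap(x+[N]^d)|,\qquad [N]:=\Z\cap[1,N].\]
Magyar \cite{M1,M2} proved that if $P$ is a non-degenerate lattice simplex, $d$ is large in terms of $P$, and $\delta^*(A)>0$, then $A$ contains an isometric copy of $\sqrt\lm P$ for all large multiples $\lm$ of a fixed integer. Similar theorems hold for trees \cite{BU,LM} and for products of simplices \cite{LM2}.

For general $P$ congruences are not the only obstruction. Bourgain observed that the identity
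\[|x|^2-2|x+y|^2+|x+2y|^2=2|y|^2\]
forces $\|2\alpha|y|^2\|<4\VE$ for every three-term progression in $\{x:\|\alpha|x|^2\|<\VE\}$, where $\|\cdot\|$ is the distance to $\Z$. Graham \cite{Gr} extended this example to every $P$ that does not lie on a sphere.

Later work has avoided these examples by restricting to spherical configurations (see \cite{X} for $\R^d$ and \cite{S} for finite fields), by replacing $A\subseteq\R^d$ with a neighborhood of $A$ \cite{FKW,Z}, or by changing the norm \cite{CMP}. This leaves open the question of which scales are forced for exact Euclidean copies of an arbitrary configuration. The multidimensional Szemer\'edi theorem \cite{FK} provides infinitely many scales, but does not allow one to prescribe them.

\subsection{New results}

We write $\rd{x}:=\lfloor x+1/2\rfloor$.

\begin{defn}[Admissible functions and nil-Bohr sets]
A function $\Z^d\to\R$ is \emph{admissible} if it is built from the coordinate functions by finitely many sums, products, multiplications by real numbers, and applications of $\rd{\,\cdot\,}$. A \emph{nil-Bohr set} is a set
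\[\{x\in\Z^d:\|c_1(x)\|<\VE,\dots,\|c_l(x)\|<\VE\}\]
with $\VE>0$ and $c_1,\dots,c_l$ admissible.
\end{defn}

Examples in $\Z$ are $q\Z$ and $\{\lm:\|\alpha\lm^2\|<\VE,\ \|\beta\lm\rd{\gamma\lm}\|<\VE\}$. Nil-Bohr sets are IP$^*$, meaning that they contain a finite sum of terms from any infinite sequence. In particular they are syndetic, see \cite{BHM,BL}. The name comes from their description as sets of return times in nilsystems \cite[Theorem B]{HSY}.

Our main result is the following.

\begin{thm}[Arbitrary Configurations]\label{main}
Let $P\subseteq\Z^m$ have $k+1\geq3$ points, let $d\geq5km$, and let $A\subseteq\Z^d$ satisfy $\delta^*(A)\geq\delta>0$.

There is a nil-Bohr set $B\subseteq\Z$ such that $A$ contains an isometric copy of $\sqrt\lm P$ for every positive $\lm\in B$.

In fact, there is $c=c(\delta,k,d)>0$ such that for every positive $\lm\in B$ some isometric copy $\{v_0,\dots,v_k\}\subseteq\Z^d$ of $\sqrt\lm P$ satisfies
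\begin{equation}\label{many}
\delta^*\bigl((A-v_0)\cap\dots\cap(A-v_k)\bigr)\geq c.
\end{equation}
\end{thm}

We stress that the dimension does not depend on $\delta$ and that there is no exceptional set of scales. The proof gives no bounds for $B$, and we do not expect the condition $d\geq 5km$ to be sharp.

\begin{cor}[Bounded Gaps]\label{gaps}
In the setting of Theorem \ref{main}, the set of $\lm\in\N$ for which $A$ contains an isometric copy of $\sqrt\lm P$ is IP$^*$ in $\N$, and so has bounded gaps. This applies in particular to the squared lengths $|y|^2$ of the progressions $x,x+y,\dots,x+ky$ in a dense subset of $\Z^{5k}$.
\end{cor}

Our second result shows that nil-Bohr sets are the right class.

\begin{thm}[Optimality]\label{sharp}
For every nil-Bohr set $B\subseteq\Z$ there is $k\geq2$ with the following property. For every $d$ there is a syndetic set $A\subseteq\Z^d$ such that $|y|^2\in B$ whenever $x,x+y,\dots,x+ky\in A$.
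\end{thm}

Together the two theorems characterize the unavoidable sets of scales.

\begin{cor}[Unavoidable Scales]\label{char}
For $\Lambda\subseteq\N$ the following are equivalent.
\begin{itemize}
\item[(i)] For all $P$, $d$ and $A$ as in Theorem \ref{main}, the set $A$ contains an isometric copy of $\sqrt\lm P$ for some $\lm\in\Lambda$.
\item[(ii)] $\Lambda$ meets every nil-Bohr set.
\end{itemize}
\end{cor}

These results may be compared with the description of common differences of progressions in subsets of $\Z$ by Huang, Shao and Ye \cite[Theorem A]{HSY}, which builds on \cite{BHK}. They prove the one-dimensional counterpart of Theorem \ref{sharp}, and a counterpart of Theorem \ref{main} up to a set of density zero.

\subsection{Outline of paper}

In Section \ref{S2} we reduce Theorem \ref{main} to a generalized von Neumann inequality, Proposition \ref{vN}, and a recurrence theorem for nilsystems, Proposition \ref{nil}. The use of nilfactors in geometric density problems goes back to Ziegler \cite{Z}. Proposition \ref{vN} is proved in Section \ref{S3}.

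In Section \ref{S4} we deduce Proposition \ref{nil} from an equidistribution theorem along spheres, Proposition \ref{equi}. This is proved in Section \ref{S5} using a statement about rational rotations, Proposition \ref{rot}, which we establish in Section \ref{S6}. Theorem \ref{sharp} is proved in Section \ref{S7}.

\section{Reduction to Nilsystems}\label{S2}

\subsection{Averages over spheres}

Write $P=\{p_0,\dots,p_k\}$ with $p_0=0$ and set
\[n:=5k,\qquad M:=2d^2,\qquad s:=k^M.\]
For $p\in\R^m$ and $y\in\R^n$ we regard $p\otimes y\in\R^{mn}$ as a vector of $\R^d$. Since $|p\otimes y|=|p||y|$, the points $\theta(p_j\otimes y)$ form an isometric copy of $|y|P$ for each $\theta\in\SO_d$.

Let $S_\lm:=\{y\in\Z^n:|y|^2=\lm\}$ and recall that $|S_\lm|\gg\lm^{n/2-1}$. Here $\ll$ and $\gg$ denote inequalities up to positive constants. We also write $e(x):=e^{2\pi ix}$, and $\E$ for an average.

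Proposition \ref{rot} below provides finitely supported probability measures $\rho_1,\rho_2,\dots$ on $\SO_n(\Q)$, depending only on $n$. Fix $q_t\in\N$ such that the entries of $q_t\gamma$ lie in $t!\,\Z$ for all $\gamma$ in the support of $\rho_t$.

\begin{defn}[Spherical measures and the counting function]
For $\lm\in q_t^2\N$, let $\sigma_{\lm,t}$ be the law of $q_t\gamma y$, where $\gamma$ has law $\rho_t$ and $y$ is independent and uniform in $S_{\lm/q_t^2}$. This measure is supported on $S_\lm\cap t!\,\Z^n$.

For a measure-preserving $\Z^d$-system $(X,\mu,T)$, functions $f_j:X\to[-1,1]$ and $\theta\in\SO_d(\Q)$, let
\[I_\theta(f_0,\dots,f_k)(y):=\int_X\prod_{j=0}^kf_j\bigl(T^{\theta(p_j\otimes y)}x\bigr)\,d\mu(x),\]
and put $I_\theta(f):=I_\theta(f,\dots,f)$. This is defined on the support of $\sigma_{\lm,t}$ once $t!\,\theta$ is integral.
\end{defn}

\begin{defn}[Bohr ultrafilters]
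An ultrafilter $\uu$ on $\N$ is a \emph{Bohr ultrafilter} if it contains $B\cap\N$ for every nil-Bohr set $B$. A property holds for \emph{most} $\lm$ if it holds on a member of $\uu$.
\end{defn}

Most $\lm$ are divisible by any given integer, so $\uu$ is non-principal. For admissible $c:\Z\to\R$ we have, along $\uu$:
\begin{itemize}
\item[(A1)] $\|c(\lm)\|\to0$;
\item[(A2)] for each $K\in\N$, the integer $\rd{c(\lm)}$ is divisible by $K$ for most $\lm$;
\item[(A3)] if $c$ is bounded on a member of $\uu$, then $c(\lm)\to0$.
\end{itemize}
Indeed, (A1) is the definition and (A2) is (A1) for $\rd c/K$. If $c$ had a finite limit $\beta\neq0$, then $c/(2\beta)$ would violate (A1), which gives (A3).

\subsection{The two main propositions}

Let $\|\cdot\|_{U^{r}}$ denote the Host--Kra seminorms of a $\Z^d$-system; see Section \ref{box}.

\begin{propn}[Generalized von Neumann]\label{vN}
For every $R\in\N$ there are $\theta_1,\dots,\theta_R\in\SO_d(\Q)$ with the following property. Let $X$ be ergodic, let $f_0,\dots,f_k:X\to[-1,1]$, and suppose $\|f_j\|_{U^{s+1}}=0$ for some $j$. If all $t!\,\theta_i$ are integral, then
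\[\limsup_{\lm\to\infty,\ q_t^2|\lm}\ \E_{i\in[R]}\int|I_{\theta_i}(f_0,\dots,f_k)|\,d\sigma_{\lm,t}\leq(M/R)^{2^{-k-1}}.\]
\end{propn}

\begin{propn}[Recurrence in nilsystems]\label{nil}
There is $c_0=c_0(\delta,k,s)>0$ with the following property. Let $X$ be an ergodic $s$-step $\Z^d$-nilsystem and let $f:X\to[0,1]$ be continuous with $\int f\geq\delta/2$. For every $\theta\in\SO_d(\Q)$ and every Bohr ultrafilter $\uu$,
\[\liminf_{t\to\infty}\ \lim_{\lm\to\uu}\int I_\theta(f)\,d\sigma_{\lm,t}\geq c_0.\]
\end{propn}

\subsection{Reduction of Theorem \ref{main} to Propositions \ref{vN} and \ref{nil}}

Put $c=c_0/5$ and call $\lm\in\N$ \emph{bad} if no copy of $\sqrt\lm P$ satisfies \eqref{many}. Suppose that every nil-Bohr set contains a bad $\lm$. A finite intersection of nil-Bohr sets contains another one, so there is a Bohr ultrafilter $\uu$ for which most $\lm$ are bad.

Furstenberg's correspondence principle gives an ergodic system $(X,\mu,T)$ and a set $E$ with $\mu(E)\geq\delta$ such that
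\[\delta^*\Bigl(\bigcap_j(A-v_j)\Bigr)\geq\mu\Bigl(\bigcap_jT^{-v_j}E\Bigr)\quad\text{for all }v_0,\dots,v_k\in\Z^d.\]
Let $f_s$ be the conditional expectation of $1_E$ on the Host--Kra factor of order $s$, so that $\|1_E-f_s\|_{U^{s+1}}=0$. This factor is an inverse limit of ergodic $s$-step nilsystems, by \cite{HK} for $\Z$ and \cite{Gri} for $\Z^d$; see also \cite[Theorem 5.12]{CS}. Hence there is a continuous $[0,1]$-valued function $f$ on an $s$-step nilfactor with
\[\|f_s-f\|_1\leq\min\Bigl\{\frac\delta2,\frac{c_0}{4(k+1)}\Bigr\}.\]

Choose $R$ with $(k+1)(M/R)^{2^{-k-1}}\leq c_0/4$, and take $\theta_i$ from Proposition \ref{vN}. By Proposition \ref{nil} we can fix a large $t$ with
\[\lim_{\lm\to\uu}\E_{i\in[R]}\int I_{\theta_i}(f)\,d\sigma_{\lm,t}\geq\frac{3c_0}4.\]
Replacing $f$ by $f_s$ changes the left side by at most $c_0/4$. So does replacing $f_s$ by $1_E$, one factor at a time, by Proposition \ref{vN}. Thus for most $\lm$ there are $i$ and $y\in S_\lm\cap t!\,\Z^n$ with $I_{\theta_i}(1_E)(y)\geq c$. Such $\lm$ are not bad, a contradiction.\qed

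\section{Proof of Proposition \ref{vN}}\label{S3}

\subsection{Box seminorms and a Bessel inequality}\label{box}

We recall some facts from \cite{H,TZ}, none of which requires ergodicity. For subgroups $H_1,\dots,H_r$ of $\Z^d$ and a bounded real function $F$ on a $\Z^d$-system, the \emph{box seminorm} is given by
\begin{equation}\label{boxdef}
\|F\|_{H_1,\dots,H_r}^{2^r}=\lim\ \E_{h_l^0,h_l^1}\int\prod_{\omega\in\{0,1\}^r}T^{h_1^{\omega_1}+\dots+h_r^{\omega_r}}F,
\end{equation}
where $h_l^0,h_l^1$ run over F{\o}lner sets of $H_l$. When all $H_l=\Z^d$ it is $\|F\|_{U^r}$.

\begin{itemize}
\item[(B1)] The seminorm is symmetric in the $H_l$ and is at most $\|F\|_{2^r}$. For $r\geq2$, \eqref{boxdef} is the mean over $h\in H_1$ of $\|F\cdot T^hF\|_{H_2,\dots,H_r}^{2^{r-1}}$.
\item[(B2)] There is a factor $Z_{H_1,\dots,H_r}$ such that the seminorm of $F$ vanishes exactly when $\E(F\,|\,Z_{H_1,\dots,H_r})=0$. It is generated by the dual functions, that is, the limits of the averages in \eqref{boxdef} with the integral and one vertex omitted.
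\item[(B3)] The intersection of $Z_{H_1,\dots,H_r}$ and $Z_{H'_1,\dots,H'_{r'}}$ is contained in the factor associated with the $rr'$ subgroups $H_l+H'_{l'}$. This is the concatenation theorem of Tao and Ziegler \cite[Theorem 1.16]{TZ}.
\end{itemize}

The conditional expectations on these factors commute. Indeed, let $F$ be measurable with respect to some factor $Y$. By (B2) in $Y$, it is the sum of a function of seminorm zero and a function measurable with respect to the dual functions of $Y$. The latter is $\E(F\,|\,Z_{H_1,\dots,H_r})$. So this projection preserves $L^2(Y)$, and hence commutes with the projection onto $L^2(Y)$.

\begin{lem}[Rotations in general position]\label{gp}
For every $R$ there are $\theta_1,\dots,\theta_R\in\SO_d(\Q)$ with the following property. Let $\gamma\in\SO_n(\R)$, and for each of $M$ distinct indices $i$ let $v_i$ be one of the vectors $(p_j-p_{j'})\otimes\gamma e_l$, where $j\neq j'$ and $e_l$ is a standard basis vector. Then the vectors $\theta_iv_i$ span $\R^d$.
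\end{lem}

\begin{proof}
Fix the $M$ indices and the choices of $j,j',l$. Given $\gamma$ and a unit vector $\xi$, each condition $\xi\cdot\theta_iv_i=0$ defines a proper subvariety of $\SO_d(\R)$. The pairs $(\gamma,\xi)$ form a compact variety of dimension less than $M$. So the tuples $(\theta_i)$ that fail form a compact semialgebraic set of positive codimension. There are finitely many such sets, and $\SO_d(\Q)$ is dense in $\SO_d(\R)$.
\end{proof}

\begin{lem}[Bessel inequality]\label{bessel}
Let $X$ be ergodic, let $f:X\to[-1,1]$ satisfy $\|f\|_{U^{s+1}}=0$, and let $F=f\otimes f$ on $X\times X$. Let $H_{i,l}$, for $i\in[R]$ and $l\in[k]$, be subgroups of $\Z^d$ such that the sum of any $M$ of them with distinct first indices has finite index. Then
\[\sum_{i\in[R]}\|F\|_{H_{i,1},\dots,H_{i,k}}^{2^k}\leq M.\]
\end{lem}

\begin{proof}
Ergodicity gives $\|F\|_{U^s}=\|f\|_{U^{s+1}}^2=0$. The terms averaged in (B1) are non-negative. We may therefore pass to finite index subgroups one at a time, and $\|F\|_{K_1,\dots,K_s}=0$ for all $K_1,\dots,K_s$ of finite index.

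Let $\Pi_i$ be the conditional expectation on $Z_{H_{i,1},\dots,H_{i,k}}$. A product of $M$ of these projections with distinct indices is the projection onto the intersection of the factors. By (B3), applied $M-1$ times, it annihilates $F$. Decomposing $F$ into joint eigenfunctions of the $\Pi_i$ now gives $\sum_i\|\Pi_iF\|_2^2\leq M$. Finally, by (B1) and (B2), the $i$th term in the lemma is at most $\|\Pi_iF\|_{2^k}^{2^k}\leq\|\Pi_iF\|_2^2$.
\end{proof}

\subsection{From spheres to box seminorms}

Let $\tau_\lm$ be the uniform probability measure on $\{u\in\Z^5:|u|^2=\lm\}$. We use Magyar's estimate \cite[Proposition 1]{M1}: for each $0<\eta<1$ there are $Q$ and $C$ such that, for large $\lm$, one has $|\widehat{\tau_\lm}(\xi)|\leq\eta$ unless $\xi$ is within $C\lm^{-1/2}$ of $Q^{-1}\Z^5$.

As in \cite{LM}, we compare $\tau_\lm$ with the uniform measure $\chi_L$ on $Q[L]^5$. Since $\widehat{\chi_L}=1$ on $Q^{-1}\Z^5$, for each fixed $L$ and all large $\lm$ we have
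\begin{equation}\label{mult}
|\widehat{\tau_\lm}|^2\leq|\widehat{\chi_L}|^2+\eta\quad\text{everywhere.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{vN}]
Take $\theta_i$ from Lemma \ref{gp}. Only differences of the $p_j$ will matter, so after relabeling we may assume $\|f_0\|_{U^{s+1}}=0$. Fix $\gamma$ in the support of $\rho_t$, an index $i$, and $\eta$. Put $L_jy:=\theta_i(p_j\otimes q_t\gamma y)$ and $F_j:=f_j\otimes f_j$. Then
\[a_i(y):=|I_{\theta_i}(f_0,\dots,f_k)(q_t\gamma y)|^2=\int_{X\times X}\prod_{j=0}^kT^{L_jy}F_j.\]

Split $\Z^n$ into $k$ coordinate blocks $\Z^5$ and write $y=y_1+\dots+y_k$ accordingly. If $y$ is uniform in $S_\lm$ and we condition on the values $|y_l|^2=\lm_l$, then the $y_l$ are independent with laws $\tau_{\lm_l}$. For fixed $C'$, only $O(\lm^{(n-5)/2})=o(|S_\lm|)$ points have some $\lm_l\leq C'$. So we may assume that all $\lm_l$ are large.

Translate the integrand by $-\sum_{l\geq1}L_ly_l$. For $j\geq1$ the factor containing $F_j$ is then independent of $y_j$. Applying Cauchy--Schwarz once in each variable gives
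\begin{equation}\label{cs}
\bigl(\E_{y_1,\dots,y_k}a_i(y)\bigr)^{2^k}\leq\E_{y_l^0,y_l^1}\int\prod_{\omega\in\{0,1\}^k}T^{\sum_l(L_0-L_l)y_l^{\omega_l}}F_0.
\end{equation}

For each $l$, the right side is an average of expressions $\|\sum_u\tau_{\lm_l}(u)T^{(L_0-L_l)u}\Phi\|_2^2$, with $u$ in the $l$th block and $|\Phi|\leq1$. By the spectral theorem and \eqref{mult}, each is at most $\eta$ plus the same expression with $\chi_L$ in place of $\tau_{\lm_l}$. We make this replacement for $l=1,\dots,k$ in turn, and let $\lm\to\infty$ and then $L\to\infty$. The result is
\[\limsup_{\lm\to\infty}\bigl(\E_{y\in S_\lm}a_i(y)\bigr)^{2^k}\leq\|F_0\|_{H_{i,1},\dots,H_{i,k}}^{2^k}+k\eta,\]
where $H_{i,l}$ is the image of the $l$th block under $Q(L_0-L_l)$.

By Lemma \ref{gp} these subgroups satisfy the hypothesis of Lemma \ref{bessel}. Jensen's inequality therefore gives
\[\limsup_{\lm\to\infty}\E_{i\in[R]}\E_{y\in S_\lm}a_i(y)^{1/2}\leq(M/R+k\eta)^{2^{-k-1}}.\]
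Let $\eta\to0$ and average over $\gamma$.
\end{proof}

\section{Proof of Proposition \ref{nil}}\label{S4}

In this section and the next, $\uu$ is a fixed Bohr ultrafilter. We write $\Lim$ for the iterated limit $\lim_{\lm\to\uu}\lim_{W\to\uu}$, which is a limit along an ultrafilter on pairs $(\lm,W)$. We shall deduce Proposition \ref{nil} from the following.

\begin{propn}[Equidistribution along spheres]\label{equi}
Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. Let $g:\R^n\times\R^d\to G$ be such that $\log g$ is a polynomial vanishing at the origin.

There are $q\in\N$ and a connected rational subgroup $G'$ such that, for all $F\in C(G/\Gamma)$,
\[\lim_{t\to\infty}\Lim\ \E_{w\in q[W]^d}\int F(g(y,w)\Gamma)\,d\sigma_{\lm,t}(y)=\int F\,dm_Y,\]
where $m_Y$ is the Haar probability measure of $Y=G'\Gamma/\Gamma$.
\end{propn}

We also need a uniform version of Leibman's nilpotent Szemer\'edi theorem.

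\begin{lem}\label{leib}
There are $r_0\in\N$ and $c_1>0$, depending only on $\delta,k,s$, with the following property. If invertible measure-preserving maps $T_1,\dots,T_k$ of a probability space generate an $s$-step nilpotent group and $\mu(E)\geq\delta/8$, then
\[\sum_{r=1}^{r_0}\mu(E\cap T_1^{-r}E\cap\dots\cap T_k^{-r}E)\geq c_1.\]
\end{lem}

\begin{proof}
By \cite{L1}, in each such system the summand is positive for some $r\geq1$. Let $\mathcal G$ be the free $s$-step nilpotent group on $k$ generators. By coding, it suffices to treat shift-invariant measures on $\{0,1\}^{\mathcal G}$, with $E$ the cylinder at the identity. Those with $\mu(E)\geq\delta/8$ form a compact set on which every summand is continuous, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nil}]
The finitely many connected components of $X$ are preserved by $q_0\Z^d$ for some $q_0$. Those on which $f$ has mean at least $\delta/4$ have total measure at least $\delta/4$. It suffices to bound from below the contribution of one such component $X_0$, with its normalized measure.

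Fix $x_0\in X_0$. We use the following standard facts, see \cite{L2}. One can write $X_0=G/\Gamma$ and $x_0=\Gamma$, with $G$ connected, simply connected and $s$-step nilpotent. For $v\in q_0\Z^d$ one has $T^vx_0=g_0(v)\Gamma$, where $\log g_0$ is a polynomial vanishing at $0$. Every finite index subgroup of $q_0\Z^d$ acts minimally and uniquely ergodically on $X_0$.

Put $L_jy:=\theta(p_j\otimes y)$ and apply Proposition \ref{equi} in $G^{k+1}$ to $g(y,w)=(g_0(q_0w+L_jy))_{j=0}^k$. Unique ergodicity evaluates the limit in $W$. We obtain $Y=G'\Gamma^{k+1}/\Gamma^{k+1}$ such that
\begin{equation}\label{join}
\lim_{t\to\infty}\lim_{\lm\to\uu}\int\!\!\int_{X_0}F(T^{L_0y}x,\dots,T^{L_ky}x)\,dx\,d\sigma_{\lm,t}(y)=\int F\,dm_Y
\end{equation}
for all continuous $F$. It remains to bound $\int f^{\otimes(k+1)}dm_Y$ from below.

By \eqref{join}, $m_Y$ is invariant under the diagonal action of $q_0\Z^d$. Its support $Y$ contains $(x_0,\dots,x_0)$, so it contains the whole diagonal of $X_0^{k+1}$. Comparing tangent spaces, $G'$ contains the diagonal copy of $G$. Thus $G'$ is the semidirect product of this copy and the connected rational group $J:=G'\cap(\{1\}\times G^k)$. Consequently $m_Y$ is the average over $x\in X_0$ of the Haar measures of the connected nilmanifolds $Y_x:=J(x,\dots,x)$.

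For each $x$, almost every $\kappa\in J$ acts uniquely ergodically on $Y_x$, together with all its positive powers. By Fubini's theorem we can fix $\kappa=(1,\kappa_1,\dots,\kappa_k)$ that does so for almost every $x$. For every $r\geq1$ we then have
\[\int f^{\otimes(k+1)}dm_Y=\lim_{L\to\infty}\E_{l\in[L]}\int_{X_0}f(x)f(\kappa_1^{rl}x)\cdots f(\kappa_k^{rl}x)\,dx.\]
Sum over $r\leq r_0$, and apply Lemma \ref{leib} with $T_j=\kappa_j^l$ and $E=\{x\in X_0:f(x)\geq\delta/8\}$. This shows that the left side is at least $(\delta/8)^{k+1}c_1/r_0$.
\end{proof}

\section{Proof of Proposition \ref{equi}}\label{S5}

\subsection{Two tools}

An \emph{$\SO_n$-group} will mean a unipotent $\Q$-group $N$ with an action of $\SO_n$ by automorphisms, defined over $\Q$. An \emph{irreducible quotient} of $N$ is a surjective equivariant $\Q$-homomorphism $\vp:N\to V$, where $V\neq0$ is a representation that is irreducible over $\Q$. Up to isomorphism of $V$ there are countably many of these. The first tool is proved in Section \ref{S6}.

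\begin{propn}[Averaging over rational rotations]\label{rot}
There are finitely supported probability measures $\rho_t$ on $\SO_n(\Q)$ with the following property.

Let $N$ be an $\SO_n$-group such that $N/[N,N]$ has no non-zero invariant vector. For $t$ in an infinite subset of $\N$ let $\nu_t$ be a probability measure on $N(\R)$, and put $\mu_t=\sum_\gamma\rho_t(\gamma)\,\gamma_*\nu_t$. Suppose that for every irreducible quotient $\vp:N\to V$ there is a non-zero rational linear form $\xi$ on $V$ such that
\begin{equation}\label{hyp}
\int e\bigl(a\,\xi(\vp(x))\bigr)\,d\mu_t(x)\to0\quad\text{for all }a\in\Q\setminus\{0\}.
\end{equation}
Then $\mu_t$ equidistributes in $N(\R)/\Gamma$ for every lattice $\Gamma$ of $N(\R)$ contained in $N(\Q)$.
\end{propn}

Let $\HH_r$ be the space of homogeneous harmonic polynomials of degree $r$ in $n$ variables, and let $\ev_y\in\HH_r^*$ be evaluation at $y$. The $\HH_r$ are absolutely irreducible, pairwise inequivalent, and defined over $\Q$. Schur's lemma gives the following.

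\begin{itemize}
\item[(H)] Let $V$ be irreducible over $\Q$. An equivariant harmonic polynomial map $\R^n\to V(\R)$ vanishes unless $V\cong\HH_r^*$ for some $r$. If $V=\HH_r^*$, it is a real multiple of $y\mapsto\ev_y$.
\end{itemize}

Since \eqref{hyp} involves only one linear form, we need exponential sums for only one polynomial of each degree, namely $h_r(y):=\operatorname{Re}\,(y_1+iy_2)^r\in\HH_r$.

\begin{lem}[Exponential sum estimate]\label{weyl}
Given $t,r\geq1$ and $\eta>0$, there are $K\in\N$ and $C>0$ such that for all $c\in\R$ and $\lm\in q_t^2\N$,
\[\Bigl|\int e(c\,h_r(y))\,d\sigma_{\lm,t}(y)\Bigr|\geq\eta\quad\Longrightarrow\quad\|Kc\|\leq C\lm^{-r/2}.\]
\end{lem}

\begin{proof}
Implied constants may depend on $t,r,\eta$, and we may assume $\lm$ is large. Put $Q=q_t^2$. Each lattice $q_t\gamma\Z^n$ that occurs lies between $Q\Z^n$ and $\Z^n$. Hence the sum of $e(c\,h_r(y))$ over $S_\lm\cap(b+Q\Z^n)$ has modulus $\gg\lm^{n/2-1}$ for some $b\in[Q]^n$. This sum equals
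\[\int_0^1S(\alpha)\prod_{j=3}^nG_j(\alpha)\,e(-\alpha\lm)\,d\alpha,\]
where
\[S(\alpha)=\sum_{y_1,y_2}e\bigl(c\,h_r(y)+\alpha(y_1^2+y_2^2)\bigr),\qquad G_j(\alpha)=\sum_{y_j}e(\alpha y_j^2),\]
and all sums are over $|y_j|\leq\sqrt\lm$ with $y_j\equiv b_j\pmod Q$.

The classical mean square bound for sums of three squares gives $\int_0^1|G_j|^6\ll\lm^2$. As $n\geq8$, it follows that $\int_0^1\prod_j|G_j|\ll\lm^{n/2-2}$. So $|S(\alpha)|\gg\lm$ for some $\alpha$.

Substitute $y_j=b_j+Qu_j$. By Weyl's inequality, in the form of Proposition 2.2 of the erratum to \cite{GT}, there is a positive integer $K'\ll1$ such that $\|K'\beta\|\ll\lm^{-l/2}$ for each coefficient $\beta$ of degree $l\geq1$ of the phase. We now recover $c$.
\begin{itemize}
\item If $r\geq3$, the coefficient of $u_1^r$ is $cQ^r$.
\item If $r=2$, the coefficients of $u_1^2$ and $u_2^2$ differ by $2cQ^2$.
\item If $r=1$, the coefficients of $u_1$ and $u_1^2$ are $cQ+2\alpha b_1Q$ and $\alpha Q^2$, and $cQ^2$ is a bounded integer combination of them.
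\end{itemize}
The lemma follows on taking $K$ to be $2Q^{r+1}$ times a common multiple of the possible $K'$.
\end{proof}

\subsection{A minimal equivariant model}

We lift $g$ to a group on which rotations act. We then remove rational and slowly varying parts, in the manner of the factorization theorem of Green and Tao \cite{GT}. Properties (A1)--(A3) ensure that these parts have no effect in the limit.

Give $G$ the $\Q$-structure determined by $\Gamma$, and let $\mathfrak g$ be its Lie algebra. Let $\mathcal R$ be the algebra of admissible functions of $\lm$. Let $\mathcal P$ be the algebra of polynomials in $(y,w)$ with coefficients in $\R+\mathcal R$ and constant coefficient in $\mathcal R$.

Each element of $\mathcal P$ agrees, on the real sphere $|y|^2=\lm$, with a unique polynomial that is harmonic in $y$. It is obtained by expanding into spherical harmonics and replacing $|y|^2$ by $\lm$. This \emph{harmonic representative} again lies in $\mathcal P$, and passing to it preserves equivariance.

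\begin{defn}[Models]
A \emph{model} consists of an $\SO_n$-group $N$, a $\Q$-homomorphism $\pi:N\to G$, and maps $z=z_\lm:\R^n\times\R^d\to N(\R)$ such that
\begin{itemize}
\item[(M1)] $\log z$ has coordinates in $\mathcal P$ and is harmonic in $y$;
\item[(M2)] $z(\gamma y,w)=\gamma z(y,w)$ for all $\gamma\in\SO_n(\R)$;
\item[(M3)] for some $q$, the distance from $\pi(z(y,w))\Gamma$ to $g(y,w)\Gamma$ tends to $0$ along $\uu$, uniformly for $(y,w)\in q\Z^{n+d}$ with $|y|^2=\lm$.
\end{itemize}
\end{defn}

Models exist. Consider the polynomial maps $\psi$ from $n\times n$ matrices to $\mathfrak g$ of degree at most that of $\log g$. Under the pointwise bracket they generate a finite-dimensional nilpotent Lie algebra, on which $\SO_n$ acts by $(\gamma\psi)(\Xi)=\psi(\Xi\gamma)$. Let $N$ be the corresponding group and $\pi$ evaluation at the identity matrix. For $\log z$ take the harmonic representative of $(y,w)\mapsto(\Xi\mapsto\log g(\Xi y,w))$.

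Given a model and an irreducible quotient $\vp:N\to\HH_r^*$, we can use (H) to write
\[\vp(z(y,w))=\sum_ac_a(\lm)\,w^a\,\ev_y,\]
where $a$ runs over finitely many multi-indices. Call $\vp$ \emph{major} if there are $K\in\N$ and $C$ such that, for most $\lm$,
\begin{equation}\label{major}
\|Kc_0(\lm)\|\leq C\lm^{-r/2}\qquad\text{and}\qquad Kc_a(\lm)\in\Z\ \text{ for all }a\neq0.
\end{equation}

\begin{lem}\label{min}
In a model with $\dim N$ minimal, every irreducible quotient has target isomorphic to some $\HH_r^*$, and none is major.
\end{lem}

\begin{proof}
If the target of $\vp$ is not of this form, then $z$ takes values in $\ker\vp$ by (H), contradicting minimality.

Suppose $\vp$ is major. Write $c_a=\alpha_a+c_a^*$ with $\alpha_a\in\R$ and $c_a^*\in\mathcal R$, where $\alpha_0=0$ if $r=0$. By (A1) and \eqref{major}, every $K\alpha_a$ is an integer. Put
\[c_a':=\alpha_a+\rd{c_a^*},\qquad c_a'':=c_a^*-\rd{c_a^*}\in\mathcal R.\]
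Then $c''_a\to0$, and $\|Kc_a\|=K|c_a''|$ for most $\lm$. So for most $\lm$ we have $c_a''=0$ for $a\neq0$, and the admissible function $\lm^r(c_0'')^2$ is at most $C^2$. By (A3) this function tends to $0$.

By complete reducibility there is an equivariant rational linear map $\iota$ from $\HH_r^*$ to the Lie algebra of $N$ with $\vp(\exp\iota(v))=v$. Define
\[z_{\rm sm}:=\exp\iota\Bigl(\sum_ac_a''w^a\ev_y\Bigr),\qquad z_{\rm rat}:=\exp\iota\Bigl(\sum_ac_a'w^a\ev_y\Bigr).\]
Since $|\ev_y|\ll\lm^{r/2}$ on $|y|^2=\lm$, the map $z_{\rm sm}$ tends to the identity along $\uu$, uniformly on this sphere and in $w$.

The set $\log\Gamma$ contains a lattice of $\mathfrak g(\Q)$. Therefore, for a suitable $q'$ and most $\lm$, we have $\pi(z_{\rm rat})\in\Gamma$ on $q'\Z^{n+d}$. Indeed, the terms containing $\alpha_a$ form a fixed rational polynomial without constant term, and the coefficients $\rd{c_a^*}$ are as divisible as we wish by (A2).

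The map $z_{\rm sm}^{-1}\,z\,z_{\rm rat}^{-1}$ thus satisfies (M2) and (M3), and it takes values in $\ker\vp$. Its logarithm has coordinates in $\mathcal P$ by the Baker--Campbell--Hausdorff formula. Passing to the harmonic representative gives a model with group $\ker\vp$, again a contradiction.
\end{proof}

Fix a minimal model, an integer $q$ as in (M3), and a lattice $\Gamma'\subseteq N(\Q)$ with $\pi(\Gamma')\subseteq\Gamma$. Let $m_N$ be the Haar measure on $N(\R)/\Gamma'$. From now on $w$ is averaged over $q[W]^d$. By (M3), Proposition \ref{equi} holds with $G'=\pi(N(\R))$ once we show that
\begin{equation}\label{goal}
\lim_{t\to\infty}\Lim\ \E_w\int F(z(y,w)\Gamma')\,d\sigma_{\lm,t}(y)=\int F\,dm_N
\end{equation}
for all continuous $F$.

\subsection{Equidistribution on boxes}

\begin{lem}\label{boxes}
For every $\VE>0$ and every continuous $F$,
\[\Lim\ \E_w\,\E_{y\in[\VE\sqrt\lm]^n}F(z(y,w)\Gamma')=\int F\,dm_N.\]
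\end{lem}

\begin{proof}
Suppose not. We apply the multiparameter equidistribution theorem of Green and Tao \cite[Theorem 8.6]{GT}, in the form given in the erratum. The nilmanifold is fixed, the degree is bounded, and all sides of the box tend to infinity. The theorem therefore gives a non-zero $\Q$-homomorphism $\eta$ from $N$ to the additive group such that each non-constant monomial $y^bw^a$ of $\eta(z)$ has coefficient within $O(\lm^{-|b|/2}W^{-|a|})$ of $\Z$. There are finitely many possibilities for $\eta$, so we may take it to be fixed along the ultrafilter. As $W$ tends to infinity first, the coefficients with $a\neq0$ are integers for most $\lm$.

By Lemma \ref{min}, $N/[N,N]$ is a direct sum of spaces $\HH_r^*$. If $(h_{r,j})_j$ is a rational basis of $\HH_r$, we can thus write $\eta=\sum_{r,j}h_{r,j}\circ\vp_{r,j}$, with equivariant $\Q$-homomorphisms $\vp_{r,j}:N\to\HH_r^*$ that are not all zero. The function $c_a$ attached to $\vp_{r,j}$ is the coefficient of $h_{r,j}(y)w^a$ in $\eta(z)$. It is a fixed rational combination of the coefficients of the $y^bw^a$ with $|b|=r$. So every non-zero $\vp_{r,j}$ is major, contradicting Lemma \ref{min}.
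\end{proof}

\subsection{From boxes to spheres}

Write the Lie algebra of $N$ as $\nn_0\oplus\mathfrak v$, where $\nn_0$ is the subalgebra of invariant vectors and $\mathfrak v$ is the sum of the non-trivial irreducible subrepresentations. Since $[\nn_0,\mathfrak v]\subseteq\mathfrak v$, the subalgebra $\nn_1$ generated by $\mathfrak v$ is an ideal. Let $N_0$ and $N_1$ be the corresponding $\Q$-groups. Then $N=N_0N_1$, and $N_1/[N_1,N_1]$ has no non-zero invariant vector.

The $\nn_0$-component of $\log z$ is radial and harmonic in $y$, so it does not depend on $y$. Write its exponential as $\beta b$, where $b=b(\lm,w)\in\Gamma'\cap N_0(\R)$ and $\beta=\beta(\lm,w)$ lies in a fixed compact set $\mathcal C\subseteq N_0(\R)$. Then
\[z(y,w)\Gamma'=\beta\,z^*(y,w)\Gamma',\qquad\text{where }z^*:=\beta^{-1}z\,b^{-1}\in N_1(\R).\]

The map $z^*$ is equivariant in $y$. Modulo $[\nn_1,\nn_1]$, its logarithm is a linear function of the $\mathfrak v$-component of $\log z$, with coefficients independent of $y$. Hence $\vp(z^*)$ is harmonic in $y$ for every irreducible quotient $\vp:N_1\to V$. By (H) it vanishes unless $V\cong\HH_r^*$, necessarily with $r\geq1$. In that case
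\[\vp(z^*(y,w))=c_\vp(\lm,w)\,\ev_y\qquad\text{for all }y\in\R^n.\]

\begin{lem}\label{minor}
Every irreducible quotient $\vp$ of $N_1$ has target isomorphic to some $\HH_r^*$. Moreover, for all $K\in\N$ and $C>0$, the proportion of $w$ with $\|Kc_\vp(\lm,w)\|\leq C\lm^{-r/2}$ has $\Lim$ equal to $0$.
\end{lem}

\begin{proof}
Choose a lattice $V_\Z\subseteq V(\Q)$ containing $\vp(\Gamma'\cap N_1)$ and, if $V=\HH_r^*$, all $K^{-1}\ev_y$ with $y\in\Z^n$. For $\VE\geq0$ let
\[Z_\VE:=\mathcal C\,\{x\in N_1(\R):\operatorname{dist}(\vp(x),V_\Z)\leq\VE\}\,\Gamma'/\Gamma'.\]
These sets are compact and decrease to $Z_0$. Since $N_0\cap N_1\subseteq\ker\vp$, the set $N_0\ker\vp$ has dimension $\dim N-\dim V$. Countably many of its right translates cover $Z_0$, so $m_N(Z_\VE)\to m_N(Z_0)=0$.

If $V$ is not isomorphic to any $\HH_r^*$, then all points $z(y,w)\Gamma'$ lie in $Z_0$, contradicting Lemma \ref{boxes}. Otherwise, let $w$ satisfy the inequality in the statement and let $0<\VE<1$. Then $z(y,w)\Gamma'\in Z_{C'\VE}$ for all $y\in[\VE\sqrt\lm]^n$, with $C'$ independent of $\VE$, $\lm$ and $w$. By Lemma \ref{boxes} the limiting proportion of such $w$ is at most $m_N(Z_{C'\VE})$. Let $\VE\to0$.
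\end{proof}

\begin{proof}[Proof of \eqref{goal}]
Let $\overline F(x\Gamma')$ be the average of $F(xx_1\Gamma')$ over $x_1\in N_1(\R)/(\Gamma'\cap N_1)$. This function is continuous and $N_1(\R)$-invariant, so $\overline F(z(y,w)\Gamma')=\overline F(\beta\Gamma')$ for all $y$. Lemma \ref{boxes} gives $\Lim\E_w\overline F(\beta\Gamma')=\int F\,dm_N$. It therefore suffices to show that $\lim_t\Lim\E_wD_t(\lm,w)=0$, where
\[D_t(\lm,w):=\Bigl|\int F(\beta z^*(y,w)\Gamma')\,d\sigma_{\lm,t}(y)-\overline F(\beta\Gamma')\Bigr|.\]

Suppose instead that $\Lim\E_wD_t>2\VE>0$ for infinitely many $t$. For each such $t$, the set of $w$ with $D_t>\VE$ has positive limiting proportion. Enumerate the pairs $(\vp,a)$, where $\vp:N_1\to\HH_r^*$ is an irreducible quotient and $a\in\Q\setminus\{0\}$. For fixed $t$ and a fixed pair, Lemmas \ref{weyl} and \ref{minor} show that
\begin{equation}\label{small}
\Bigl|\int e\bigl(a\,c_\vp(\lm,w)\,h_r(y)\bigr)\,d\sigma_{\lm,t}(y)\Bigr|<1/t
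\end{equation}
outside a set of $w$ of limiting proportion $0$. We can thus choose $(\lm_t,w_t)$ such that $D_t(\lm_t,w_t)>\VE$ and \eqref{small} holds for the first $t$ pairs.

Let $\nu_t$ be the law of $z^*_{\lm_t}(q_ty,w_t)$ for $y$ uniform in $S_{\lm_t/q_t^2}$. By equivariance, the measure $\mu_t$ of Proposition \ref{rot} is the image of $\sigma_{\lm_t,t}$ under $z^*_{\lm_t}(\cdot,w_t)$. By \eqref{small} it satisfies \eqref{hyp} with $\xi=h_r$. So it equidistributes in $N_1(\R)/(\Gamma'\cap N_1)$. Along a subsequence on which $\beta(\lm_t,w_t)$ converges, this gives $D_t(\lm_t,w_t)\to0$, a contradiction.
\end{proof}

\section{Averaging over Rational Rotations}\label{S6}

We now prove Proposition \ref{rot}. Although $\SO_n(\R)$ is compact, unipotent flows are available at a finite place, as in the work of Ellenberg and Venkatesh \cite{EV}. Adding invariance under a suitable diagonal element is an idea of Mozes \cite{Mo}.

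For a $\Q$-group $L$ write $L_S:=L(\R)\times L(\Q_5)$. We use the measure classification of Ratner \cite{R} and Margulis--Tomanov \cite{MT}, in the following form due to Tomanov \cite{T}.

\begin{propn}[Measure classification \cite{T}]\label{ratner}
Let $L$ be a connected $\Q$-group, $\Delta$ an $S$-arithmetic lattice in $L_S$, and $U\subseteq L_S$ a subgroup generated by one-parameter unipotent subgroups. Let $\mu$ be an ergodic $U$-invariant probability measure on $L_S/\Delta$.

There are a $\Q$-subgroup $J$, a finite index subgroup $J'$ of $J_S$, and $\ell_0\in L_S$ such that $U\subseteq\ell_0J'\ell_0^{-1}$ and $\mu$ is the $\ell_0J'\ell_0^{-1}$-invariant measure on the closed orbit $\ell_0J'\Delta/\Delta$.
\end{propn}

\subsection{The measures $\rho_t$}

Let $H=\mathrm{Spin}_n$, and fix an $S$-arithmetic subgroup $\Gamma_H$. It is a cocompact lattice in $H_S$. Let $\mathcal F$ be a relatively compact fundamental domain for $H_S/\Gamma_H$ with null boundary.

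Since $-1$ is a square in $\Q_5$, the group $H$ splits over $\Q_5$. Let $U\subseteq H(\Q_5)$ be the unipotent radical of a Borel subgroup. By the Howe--Moore theorem, a $U$-invariant vector in $L^2(H_S/\Gamma_H)$ is $H(\Q_5)$-invariant, and by strong approximation it is then constant. So $U$ acts ergodically on $H_S/\Gamma_H$.

Let $\mathsf a\in H(\Q_5)$ be the value at $5$ of the sum of the positive coroots. It normalizes $U$, and it multiplies each highest weight vector of non-zero weight by a positive power of $5$. Hence
\begin{equation}\label{contract}
\mathsf a\text{ contracts }V(\Q_5)^U\text{ whenever $V$ has no non-zero $H$-invariant vector.}
\end{equation}

The group $\Theta=\langle\mathsf a\rangle U$ is solvable, hence amenable. So it carries compactly supported probability measures $\kappa_t$ such that $u_*\kappa_t-\kappa_t\to0$ in total variation for every $u\in\Theta$. For $u\in\Theta$ and $h\in\mathcal F$, define $\gamma(u,h)\in\Gamma_H$ by $uh\in\mathcal F\gamma(u,h)$.

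We let $\rho_t$ be the law of the image of $\gamma(u,h)$ in $\SO_n(\Q)$, where $u$ has law $\kappa_t$ and $h$ is independent and uniform in $\mathcal F$. It is finitely supported because $\Gamma_H$ is discrete.

\subsection{Proof of Proposition \ref{rot}}

Choose a lattice $\mathfrak l$ in the rational Lie algebra of $N$ such that $\mathfrak l[1/5]$ is $\Gamma_H$-invariant. After multiplying it by an integer, we may assume that the group law has integer coefficients in a basis of $\mathfrak l$ and that $\exp\mathfrak l\subseteq\Gamma$. Put $\Gamma_N=\exp(\mathfrak l[1/5])$.

The quotient of $N_S/\Gamma_N$ by the compact group $\exp(\mathfrak l\otimes\Z_5)$ is $N(\R)/\exp\mathfrak l$. Regard $N(\R)$ as $N(\R)\times\{1\}\subseteq N_S$. It is then enough to show that every weak limit $\mu$ of the $\mu_t$ on $N_S/\Gamma_N$ is the Haar measure.

\emph{Step 1: An invariant lift.}
Let $L=H\ltimes N$ and $\Delta=\Gamma_H\ltimes\Gamma_N$. Each point of the compact space $L_S/\Delta$ is uniquely of the form $hx\Delta$, with $h\in\mathcal F$ and $x\in N_S/\Gamma_N$. In these coordinates $u\in\Theta$ replaces $x$ by its image under the automorphism $\gamma(u,h)$.

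Let $\widetilde\mu_t$ be the law of $uhx\Delta$, with $u,h$ as above and $x$ independent of them with law $\nu_t$. It projects to the Haar measure on $H_S/\Gamma_H$, and its $x$-marginal is $\mu_t$. Pass to a subsequence along which $\mu_t\to\mu$ and $\widetilde\mu_t\to\widetilde\mu$. Then $\widetilde\mu$ is $\Theta$-invariant and projects to the Haar measure on $H_S/\Gamma_H$. Its $x$-marginal is $\mu$, since $\partial\mathcal F$ is null.

\emph{Step 2: The ergodic components.}
As $U$ is ergodic on $H_S/\Gamma_H$, almost every $U$-ergodic component of $\widetilde\mu$ also projects to the Haar measure there. Apply Proposition \ref{ratner} to such a component. The group $J$ maps onto $H$, for otherwise the projection would be carried by a null set.

If $J\supseteq N$, then $J=L$. Since $L_S$ is generated by divisible subgroups, $J'=L_S$, and the component is the Haar measure.

Otherwise the image of $J\cap N$ in $N/[N,N]$ is a proper $H$-invariant subspace. So $J\cap N$ lies in the kernel of an irreducible quotient $\vp:N\to V$. Let $L$ act affinely on $V$ by
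\[hx\cdot v=h(v+\vp(x)).\]
The action of $J$ factors through $J/(J\cap N)\cong H$, so by complete reducibility it fixes a point $v_0\in V(\Q)$. Choose a finitely generated $\Gamma_H$-invariant $\Z[1/5]$-module $\mathcal V\subseteq V(\Q)$ containing $v_0$ and $\vp(\Gamma_N)$. It is discrete in $V_S$ and $\Delta$-invariant.

For every $\ell\in\ell_0J'\Delta$, the set $\ell\cdot\mathcal V$ contains the point $\ell_0\cdot v_0$, which is fixed by $U$. Thus the component is carried by the union, over $C,C'\in\N$, of the sets
\[\Sigma(C,C'):=\bigl\{\ell\Delta:\ \ell\cdot\mathcal V\text{ contains some }(v,v')\text{ with }|v|\leq C,\ v'\in V(\Q_5)^U,\ |v'|_5\leq C'\bigr\}.\]
Here $|\cdot|$ is an $H(\R)$-invariant norm on $V(\R)$ and $|\cdot|_5$ is a norm on $V(\Q_5)$. There are only countably many pairs $(\vp,\mathcal V)$. So it remains to prove that $\widetilde\mu(\Sigma(C,C'))=0$ for each of them.

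\emph{Step 3: The exceptional sets are null.}
By \eqref{contract}, for each $\VE>0$ some power of $\mathsf a$ maps $\Sigma(C,C')$ into $\Sigma(C,\VE)$. The latter sets decrease to $\Sigma(C,0)$, because $\ell\cdot\mathcal V$ is closed and discrete. Since $\widetilde\mu$ is $\mathsf a$-invariant,
\[\widetilde\mu(\Sigma(C,C'))\leq\widetilde\mu(\Sigma(C,0)).\]

Take $\xi$ as in \eqref{hyp}, scaled so that $\xi(\mathcal V)\subseteq\Z[1/5]$. Let $\chi:(\R\times\Q_5)/\Z[1/5]\to\R/\Z$ be the character $(u,u')\mapsto u-\{u'\}$, where $\{u'\}$ is the $5$-adic fractional part. For $j\in\N$ the function
\[\chi_j(x):=\chi\bigl(5^{-j}\xi(\vp(x))\bigr)\]
is continuous on $N_S/\Gamma_N$. By \eqref{hyp} and Weyl's criterion, it is uniformly distributed in $\R/\Z$ under $\mu$.

On the other hand, if $hx\Delta\in\Sigma(C,0)$, then $\vp(x)\in(v,0)+\mathcal V$ for some $|v|\leq C$, and so $\|\chi_j(x)\|\ll5^{-j}$. Therefore $\widetilde\mu(\Sigma(C,0))\ll5^{-j}$ for every $j$, and this set is null. It follows that $\widetilde\mu$ is the Haar measure, and hence so is $\mu$.\qed

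This completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{sharp}}\label{S7}

Let $B=\{\lm:\|c_1(\lm)\|<\VE,\dots,\|c_l(\lm)\|<\VE\}$, and fix expressions for the $c_i$. Assign a degree to each subexpression as follows: $\lm$ has degree $1$, a sum has the larger of the two degrees, degrees add in a product, and the other two operations preserve the degree. Let $k$ be twice the largest degree that occurs.

We claim that some nil-Bohr set $A\subseteq\Z^d$ has the required property. If not, there is an ultrafilter on the pairs $(x,y)\in\Z^d\times\Z^d$ with $|y|^2\notin B$ along which
\begin{equation}\label{ap}
\|u(x+jy)\|\to0\quad\text{for all admissible }u:\Z^d\to\R\text{ and }0\leq j\leq k.
\end{equation}
We show by induction that each subexpression $c$ has the following two properties.
\begin{itemize}
\item[(a)] For most $(x,y)$ there is a real polynomial $\Phi_c$ of degree at most $2\deg c$, depending on $(x,y)$, such that $c(|ax+by|^2)=\Phi_c(a,b)$ for all integers $0\leq a,b\leq k(k+1)$.
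\item[(b)] The coefficients of $\Phi_c$ tend to $0$ modulo $1$.
\end{itemize}

First, (a) implies (b). A polynomial of degree at most $k$ is determined by its values at the points $(a,aj)$ with $1\leq a\leq k+1$ and $0\leq j\leq k$. So each coefficient of $\Phi_c$ is a sum of terms $\alpha\,c(a^2|x+jy|^2)$ with fixed rational $\alpha$. Each such term tends to $0$ modulo $1$ by \eqref{ap}.

Property (a) is clear for $c(\lm)=\lm$, and it passes to sums, products and real multiples. If $c$ satisfies (a) and (b), then $\rd c$ satisfies (a), with the polynomial obtained by rounding the coefficients of $\Phi_c$. This completes the induction.

Finally, $c_i(|y|^2)=\Phi_{c_i}(0,1)$ tends to $0$ modulo $1$ for every $i$. So $|y|^2\in B$ for most $(x,y)$, a contradiction. Since nil-Bohr sets are syndetic, Theorem \ref{sharp} follows.\qed

\end{document}
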